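\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\End}{End}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\tn}{\widetilde{\nabla}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The Yamabe constant of an anti-self-dual manifold]{Harmonic spinors and the Yamabe constant of an anti-self-dual four-manifold}
\author{Claude}
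\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M^4,g)$ be a closed anti-self-dual four-manifold that is not locally conformally flat. We prove that its Yamabe constant is at most $12\sqrt2\,\pi$, with equality only for the Fubini--Study conformal class. There is no assumption on the topology. More generally, the same sharp bound holds for the Yamabe constant of the modified scalar curvature $R-6\lambda_{\max}(W^+)$, for every metric on every closed oriented four-manifold with $b_2>0$. The proof rests on a pointwise curvature estimate for a conformal metric built from a harmonic spinor.
\end{abstract}

\maketitle

\section{Introduction}

Let $M^4$ be a closed, connected, oriented four-manifold with a Riemannian metric $g$. Corresponding to the decomposition $\Lambda^2=\Lambda^2_+\oplus\Lambda^2_-$, the Weyl tensor has two parts $W^\pm$. We view them as trace-free symmetric endomorphisms of $\Lambda^2_\pm$, and write $|W^\pm|^2$ for the sum of the squares of the eigenvalues. The metric is \emph{anti-self-dual} (ASD) when $W^+=0$. Since the signature is given by
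\begin{align}\label{sig}
12\pi^2\tau(M^4)=\int\left(|W^+|^2-|W^-|^2\right)dv,
\end{align}
an ASD metric is either locally conformally flat (LCF) or lives on a manifold with $\tau<0$.

Much of the theory of ASD manifolds depends on the \emph{Yamabe constant}
\begin{align*}
Y(M^4,[g])=\inf_{\hat g\in[g]}\ \Vol(\hat g)^{-1/2}\int R_{\hat g}\,dv_{\hat g},
\end{align*}
where $R$ is the scalar curvature. Aubin \cite{Aubin} showed that $Y\le 8\sqrt6\,\pi$, the value for the round sphere. LCF metrics on connected sums of copies of $S^1\times S^3$ come arbitrarily close to this value \cite{Kob}. The basic example that is not LCF is the Fubini--Study metric $g_{FS}$ on the reverse-oriented projective plane $\CPb$, and Obata's theorem \cite{Obata} gives
\begin{align*}
Y(\CPb,[g_{FS}])=12\sqrt2\,\pi.
\end{align*}
Every connected sum $n\CPb$ carries ASD metrics with $Y>0$; see \cite{Poon,DF,Floer,Leb91}. The Yamabe constants of some degenerating families of these were studied in \cite{Via}.

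\subsection{The size of the Yamabe constant}
An ASD manifold is called \emph{unobstructed} when the linearization of $W^+$ at $g$ is surjective. Singer conjectured that $Y>0$ suffices for this. Gover and Gursky proved it when the Yamabe constant is large compared with the topology:

\begin{theorem}[\cite{GG}]\label{GGThm}
An ASD manifold with $Y>0$ and $2\chi+3\tau\ge -Y^2/24\pi^2$ is unobstructed.
\end{theorem}

This raises the question of how large $Y$ can be. The closest earlier results concern arbitrary metrics on manifolds of small second Betti number. LeBrun \cite{Leb97} proved that $Y\le12\sqrt2\,\pi$ for every metric on $\mathbb{CP}^2$. Gursky and LeBrun \cite{GL} used a spin$^c$ Dirac operator to obtain
\begin{align}\label{GLbound}
Y\le 4\pi\sqrt{2n+16}
\end{align}
on $n\CPb\,\#\,k(S^1\times S^3)$ for $n=1,2,3$. Each summand $\CPb$ adds to the right-hand side, and for $n\ge4$ it is no better than Aubin's bound. Our main result is a sharp bound for ASD metrics that does not depend on the topology.

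\begin{theorem}\label{Main}
Suppose $(M^4,g)$ is ASD and not LCF. Then
\begin{align*}
Y(M^4,[g])\le12\sqrt2\,\pi,
\end{align*}
with equality if and only if $(M^4,g)$ is conformally equivalent to $(\CPb,g_{FS})$.
\end{theorem}

We will deduce this from a statement about all metrics.

\begin{definition}
Let $\lambda_g\ge0$ be the largest eigenvalue of $W^+_g$, and let $S_g=R_g-6\lambda_g$. Set
\begin{align*}
Y^+(M^4,[g])=\inf_{\hat g\in[g]}\ \Vol(\hat g)^{-1/2}\int S_{\hat g}\,dv_{\hat g}.
\end{align*}
\end{definition}

The condition $S>0$ is the self-dual half of positive isotropic curvature \cite{MW}. Yamabe problems for modified scalar curvatures of this kind were studied in \cite{Gursky,Itoh}. For ASD metrics $Y^+=Y$, so by \eqref{sig} Theorem \ref{Main} is a special case of the following.

\begin{theorem}\label{General}
Let $g$ be any metric on a closed oriented four-manifold with $b_2(M^4)>0$. Then
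\begin{align*}
Y^+(M^4,[g])\le12\sqrt2\,\pi,
\end{align*}
with equality if and only if $(M^4,g)$ is conformally equivalent to $(\CPb,g_{FS})$ by an orientation-preserving map.
\end{theorem}

We record three consequences. The first shows that the constant cannot be lowered by adding summands.

\begin{corollary}\label{SupCor}
For all $n\ge1$ and $k\ge0$, the supremum of $Y^+$ over the conformal classes on $n\CPb\,\#\,k(S^1\times S^3)$ equals $12\sqrt2\,\pi$. It is attained only when $(n,k)=(1,0)$.
\end{corollary}

\begin{corollary}\label{PinchCor}
If a closed oriented Riemannian four-manifold satisfies
\begin{align*}
Y(M^4,[g])\ge12\sqrt2\,\pi+2\sqrt6\,\|W^+\|_{L^2},
\end{align*}
then either $b_2(M^4)=0$ or $(M^4,g)$ is conformally equivalent to $(\CPb,g_{FS})$.
\end{corollary}

\begin{corollary}\label{SingerCor}
An ASD manifold with $Y\ge12\sqrt2\,\pi$ is unobstructed, whatever its topology. If the inequality is strict, then it is LCF, and a finite cover is diffeomorphic to $S^4$ or to a connected sum of copies of $S^1\times S^3$.
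\end{corollary}

Two ideas enter the proof of Theorem \ref{General}. The first is the choice of conformal metric. As in \cite{GL}, there is a spin$^c$ structure with a harmonic spinor $\psi$ of negative chirality, unique up to scale. The Weitzenb\"ock formula for $\psi$ contains the curvature of the determinant line bundle, whose $L^2$-norm grows with $b_2$; this is the source of the loss in \eqref{GLbound}. We never use that formula. Instead we solve a linear equation to arrange that $S=24|\psi|^2$.

The second idea is to use $\psi$ as the second fundamental form of a connection on the rank three bundle $V=\mathbb C\oplus\Sp_+$, where $\Sp_+$ is the bundle of positive spinors. In the chosen metric the Laplacians of $V$ and $\End V$ reduce to first order operators (see Section \ref{WFSec}), and one can write down their Green's sections. When $b_1=0$, comparing these with the scalar Green's function near the pole gives the pointwise estimate
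\begin{align}\label{Schwarz}
\max_{M^4}S\cdot\int S\,dv\le288\pi^2.
\end{align}
The case $b_1>0$ is handled by passing to finite covers.

Both constructions are modelled on the recovery of ADHM data \cite{ADHM} from the harmonic spinors of an instanton on $\mathbb R^4$, as in \cite{CG}. The Green's section of $\End V$ was suggested by the tensor product formula of \cite{CGT}. Reading off an inequality from the constant term of a Green's function goes back to the use of the positive mass theorem in \cite{Schoen}.

We point out two things that are not proved here. Corollary \ref{SingerCor} says nothing about Singer's conjecture when $Y<12\sqrt2\,\pi$. Also, we do not determine the supremum of $Y$ over all metrics on $n\CPb$, because the term $6\lambda$ is needed to control the $\Lambda^2_+$-component of $\End V$.

\subsection{Organization}
Section \ref{BackSec} introduces the spinor, the conformal metric and the bundle $V$. The two Weitzenb\"ock formulas are derived in Section \ref{WFSec}. Section \ref{ProofSec} contains the proofs of Theorem \ref{General} and its corollaries, apart from an estimate on finite covers which is proved in the Appendix.

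\section{Background and the choice of conformal metric}\label{BackSec}

\subsection{Some conventions}
Let $\cL=\nabla^*\nabla+\frac16S$, acting on functions. Under a conformal change $\lambda$ scales like a curvature, so
\begin{align}\label{conf}
S_{f^2g}=6f^{-3}\cL_gf,\qquad Y^+=\inf_{\phi\ne0}\ \frac{6\int\phi\,\cL\phi\,dv}{\|\phi\|_{L^4}^2}.
\end{align}
Theorem \ref{General} is trivial if $Y^+\le0$. \emph{Until the proofs of the corollaries we therefore assume that $Y^+>0$ and $b_2>0$.} Then $\cL$ is positive definite, its Green's function is positive, and $[g]$ contains a smooth metric with $S>0$.

Let $d^+$ be the self-dual part of $d$ on one-forms. For $\alpha\in\Gamma(\Lambda^2_+)$ the Hodge Laplacian is
\begin{align}\label{Hodge}
2d^+d^*\alpha=\nabla^*\nabla\alpha-2W^+(\alpha)+\tfrac13R\,\alpha.
\end{align}
As $\frac13R-2W^+\ge\frac13S$, it follows that $b_+(M^4)=0$.

For spin$^c$ structures we refer to \cite{LM}. The spinor bundles are $\Sp_\pm$, Clifford multiplication satisfies $X\cdot X\cdot{}=-|X|^2$, and $D$ is the Dirac operator. The Hermitian product $\langle\cdot,\cdot\rangle$ is linear in the first variable, and $(\cdot,\cdot)$ denotes its real part. Self-dual two-forms annihilate $\Sp_-$. The map $\alpha\mapsto\ii\,\alpha\cdot{}$ identifies $\Lambda^2_+$ with the trace-free Hermitian endomorphisms of $\Sp_+$, and $\tr(\ii\,\alpha\cdot{})^2=4|\alpha|^2$. Local calculations use an orthonormal frame $e_k$ that is parallel at the point in question, and we sum over $k$.

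\subsection{The harmonic spinor}
By Donaldson's theorem \cite{Don}, a definite intersection form of a closed oriented smooth four-manifold is diagonalizable over $\mathbb Z$. So $H^2(M^4;\mathbb Z)/\text{torsion}$ has a basis $E_1,\dots,E_n$ with $E_i\cdot E_j=-\delta_{ij}$, where $n\ge1$. Following \cite{GL}, choose a spin$^c$ structure whose Chern class is
\begin{align*}
c=3E_1+E_2+\dots+E_n
\end{align*}
modulo torsion. Give the determinant line bundle a connection with harmonic curvature. Since $b_+=0$ this curvature is anti-self-dual, and the Lichnerowicz formula on $\Sp_+$ is
\begin{align}\label{Lich}
D^2\eta=\nabla^*\nabla\eta+\tfrac14R\,\eta,\qquad\eta\in\Gamma(\Sp_+).
\end{align}
Using a metric with $R\ge S>0$, we see that $D$ is injective on $\Gamma(\Sp_+)$. Its index is $(c^2-\tau)/8=-1$. Hence the kernel of $D$ on $\Gamma(\Sp_-)$ is spanned by one spinor $\psi$, and
\begin{align}\label{solv}
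D\eta=\zeta\ \text{ has a (unique) solution }\eta\quad\Longleftrightarrow\quad\int\langle\zeta,\psi\rangle\,dv=0.
\end{align}

\begin{proposition}\label{GaugeProp}
There is a metric in $[g]$ whose harmonic spinor can be scaled so that
\begin{align}\label{gauge}
S=24\rho,\qquad\text{where }\rho=|\psi|^2.
\end{align}
\end{proposition}

\begin{proof}
Let $f>0$ solve $\cL f=4|\psi|^2$. The spinor $\hat\psi=f^{-3/2}\psi$ is harmonic for $f^2g$, and \eqref{conf} gives $S_{f^2g}=24f^{-3}|\psi|^2=24|\hat\psi|^2$.
\end{proof}

From now on $g$ denotes this metric. Thus
\begin{align}\label{gauge2}
\cL=\nabla^*\nabla+4\rho,\qquad R=24\rho+6\lambda,\qquad\text{and we put}\quad m=\int\rho\,dv.
\end{align}
Because $\lambda$ is only Lipschitz, $g$ is a $C^{2,s}$ multiple of a smooth metric, for every $s<1$. This is enough for the Weitzenb\"ock formulas and the Schauder and $L^p$ estimates used below.

\subsection{The bundle $V$ and its connection}
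Write $\theta_k=e_k\cdot\psi\in\Sp_+$. These four spinors are orthogonal for $(\cdot,\cdot)$ and have squared length $\rho$. The bundle $\Sp_+$ has real rank four. To $\eta\in\Sp_+$ we associate the real one-form
\begin{align}\label{jdef}
j(X)=(\eta,\ii X\cdot\psi).
\end{align}

\begin{lemma}\label{Alg}
For sections $\eta$ of $\Sp_+$ and $\alpha$ of $\Lambda^2_+$, the following hold:
\begin{gather}
(\eta,\theta_k)\theta_k=\ii\,j\cdot\psi=\rho\eta,\qquad|j|^2=\rho|\eta|^2,\label{A1}\\
\langle\eta,\theta_k\rangle\theta_k=2\rho\eta,\qquad\langle\theta_k,\eta\rangle\theta_k=0,\label{A2}\\
\nabla_k\theta_k=0,\qquad\langle\nabla_k\eta,\theta_k\rangle=-\langle D\eta,\psi\rangle,\qquad d^*j=(D\eta,\ii\psi),\label{A3}\\
(\nabla_k\alpha)\cdot\theta_k=-2\,d^*\alpha\cdot\psi.\label{A4}
\end{gather}
\end{lemma}

\begin{proof}
The identities \eqref{A1} are the expansions of $\eta$ in the real bases $\theta_k$ and $\ii\theta_k$. They imply \eqref{A2}, since $\langle\eta,\theta_k\rangle=(\eta,\theta_k)+\ii(\eta,\ii\theta_k)$. The identities \eqref{A3} follow from $D\psi=0$ and the skew-symmetry of Clifford multiplication. For a two-form $\beta$ we have $\beta\cdot X-X\cdot\beta=2\iota_X\beta$ in the Clifford algebra. If $\beta$ is self-dual then $\beta\cdot\psi=0$, and \eqref{A4} follows.
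\end{proof}

For $\theta\in\Sp_+$ let $\theta^*=\langle\cdot,\theta\rangle$. On $V=\mathbb C\oplus\Sp_+$ define the unitary connection
\begin{align}\label{conn}
\tn_k=\nabla_k+A_k,\qquad A_k=\begin{pmatrix}0&-\theta_k^*\\ \theta_k&0\end{pmatrix}.
\end{align}
We use the same symbol for the induced connection on the real bundle $\mathcal E$ of Hermitian endomorphisms of $V$. A section of $\mathcal E$ will be written
\begin{align}\label{comp}
\Phi=(u,\eta,a,\alpha)=\begin{pmatrix}u&\eta^*\\ \eta&a+\ii\,\alpha\cdot{}\end{pmatrix},
\end{align}
with $u,a$ real and $\alpha\in\Lambda^2_+$. Its norm is
\begin{align}\label{norm}
|\Phi|^2=\tr\Phi^2=u^2+2|\eta|^2+2a^2+4|\alpha|^2.
\end{align}
Let $\Pi=(1,0,0,0)$ be the projection onto the summand $\mathbb C$.

\begin{remark}
On $(\CPb,g_{FS})$ the bundle $\End V$ is flat, and $\Pi$ is the usual embedding of the projective plane into the $3\times3$ Hermitian matrices. This explains why the estimates below are sharp.
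\end{remark}

We will need the following standard comparison; see \cite{HSU}.

\begin{lemma}\label{Kato}
Let $\cP=\tn^*\tn+4\rho+\cQ$ on $V$ or on $\mathcal E$, where $\cQ$ is a non-negative, self-adjoint, H\"older continuous endomorphism. Then $\cP$ is positive definite, and $|\cP^{-1}F|\le\cL^{-1}|F|$ pointwise.
\end{lemma}

\begin{proof}
Since $|d|\Phi||\le|\tn\Phi|$, the quadratic form of $\cP$ at $\Phi$ dominates that of $\cL$ at $|\Phi|$. Kato's inequality gives $\cL|\Phi|\le|\cP\Phi|$ weakly, and $\cL^{-1}$ preserves positivity.
\end{proof}

\section{Weitzenb\"ock formulas}\label{WFSec}

We apply Lemma \ref{Kato} to two operators. On $V$ let
\begin{align*}
\cP_0=\tn^*\tn+4\rho+\cQ_0,\qquad\cQ_0(u,\eta)=\left(0,\tfrac32\lambda\eta\right),
\end{align*}
and on $\mathcal E$ let
\begin{align*}
\cP=\tn^*\tn+4\rho+\cQ,\qquad\cQ(u,\eta,a,\alpha)=\left(0,\ \tfrac32\lambda\eta,\ 0,\ 2(\lambda-W^+)\alpha\right).
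\end{align*}
Both $\cQ_0$ and $\cQ$ are non-negative, and both vanish when $g$ is ASD.

\begin{proposition}\label{WF1}
With $\xi=D\eta-2u\psi$,
\begin{align*}
\cP_0(u,\eta)=\left(\cL u-2\langle\xi,\psi\rangle,\ D\xi\right).
\end{align*}
\end{proposition}

\begin{proof}
By \eqref{A3} we have $\nabla_kA_k=0$, so $\tn^*\tn=\nabla^*\nabla-2A_k\nabla_k-A_kA_k$. Lemma \ref{Alg} gives
\begin{align*}
-2A_k\nabla_k(u,\eta)=\left(-2\langle D\eta,\psi\rangle,\,-2\,du\cdot\psi\right),\qquad-A_kA_k(u,\eta)=(4\rho u,\,2\rho\eta).
\end{align*}
The first component of $\cP_0(u,\eta)$ is therefore $\cL u+4\rho u-2\langle D\eta,\psi\rangle$, as claimed. The second is
\begin{align*}
\nabla^*\nabla\eta+\left(6\rho+\tfrac32\lambda\right)\eta-2\,du\cdot\psi.
\end{align*}
Now $6\rho+\frac32\lambda=\frac14R$ and $du\cdot\psi=D(u\psi)$, so this equals $D\xi$ by \eqref{Lich}.
\end{proof}

\begin{theorem}\label{WF2}
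Given $\Phi=(u,\eta,a,\alpha)$, let $j$ be as in \eqref{jdef}, and put
\begin{align*}
w=u-a,\qquad\xi=D\eta-2w\psi,\qquad\beta=d^*\alpha-j.
\end{align*}
Then
\begin{align}\label{WF}
\cP\Phi=\Big(\cL u-4(\xi,\psi),\ \ D\xi-4\ii\,\beta\cdot\psi,\ \ \cL a+2(\xi,\psi),\ \ 2d^+\beta\Big).
\end{align}
\end{theorem}

\begin{proof}
As before,
\begin{align}\label{exp}
\tn^*\tn\Phi=\nabla^*\nabla\Phi-2[A_k,\nabla_k\Phi]-[A_k,[A_k,\Phi]].
\end{align}
Write $\omega=\ii\,\alpha\cdot{}$. Multiplying out the matrices, for each $k$ we find
\begin{align}\label{comm}
[A_k,\Phi]=\begin{pmatrix}-2(\eta,\theta_k)&\ast\\ (w-\omega)\theta_k&\theta_k\eta^*+\eta\theta_k^*\end{pmatrix},
\end{align}
where $\ast$ is the adjoint of the lower left entry. Applying \eqref{comm} to $\nabla_k\Phi$ and using \eqref{A3} and \eqref{A4},
\begin{align}\label{first}
[A_k,\nabla_k\Phi]=\begin{pmatrix}2(D\eta,\psi)&\ast\\ dw\cdot\psi+2\ii\,d^*\alpha\cdot\psi&\ \theta_k(\nabla_k\eta)^*+(\nabla_k\eta)\theta_k^*\end{pmatrix}.
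\end{align}
The lower right entry has trace $-2(D\eta,\psi)$. Next apply \eqref{comm} twice. By \eqref{A2} we have $\theta_k\theta_k^*=2\rho\,\mathrm{Id}$, and the lower left entry is
\begin{align*}
-2(\eta,\theta_k)\theta_k-\langle\theta_k,\eta\rangle\theta_k-4\rho\eta=-6\rho\eta.
\end{align*}
Hence
\begin{align}\label{second}
[A_k,[A_k,\Phi]]=\begin{pmatrix}-8\rho w&\ast\\ -6\rho\eta&4\rho(w-\omega)\end{pmatrix}.
\end{align}

We substitute \eqref{first} and \eqref{second} into \eqref{exp} and add $4\rho\Phi+\cQ\Phi$. The two scalar components are
\begin{align*}
\cL u-4(D\eta,\psi)+8\rho w\qquad\text{and}\qquad\cL a+2(D\eta,\psi)-4\rho w,
\end{align*}
in agreement with \eqref{WF}. The spinor component is
\begin{align}\label{spinorcomp}
\nabla^*\nabla\eta+\left(6\rho+\tfrac32\lambda\right)\eta-2\,dw\cdot\psi+4\rho\eta-4\ii\,d^*\alpha\cdot\psi.
\end{align}
Its first three terms make up $D\xi$, and by \eqref{A1} the last two make up $-4\ii\,\beta\cdot\psi$.

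The two-form component does not involve $u$ or $a$. The terms containing $\alpha$ are
\begin{align*}
\nabla^*\nabla\alpha+8\rho\alpha+2(\lambda-W^+)\alpha=2d^+d^*\alpha,
\end{align*}
by \eqref{Hodge} and \eqref{gauge2}. Since $\cP$ is formally self-adjoint, the term containing $\eta$ is the adjoint of the last term of \eqref{spinorcomp} with respect to \eqref{norm}. We have
\begin{align*}
2\int(-4\ii\,d^*\alpha\cdot\psi,\eta)\,dv=-8\int\langle d^*\alpha,j\rangle\,dv=4\int\langle\alpha,-2d^+j\rangle\,dv,
\end{align*}
so that term is $-2d^+j$.
\end{proof}

\section{Proof of Theorem \ref{General}}\label{ProofSec}

\subsection{The pointwise estimate}
Fix $y\in M^4$, and let $G>0$ be the solution of $\cL G=\delta_y$. Since $\cL1=4\rho$, we have $\int G\rho\,dv=\frac14$. By \eqref{solv} there is a unique $\eta$ with
\begin{align}\label{etadef}
D\eta=2\Big(G-\frac1{4m}\Big)\psi.
\end{align}
Let $j$ be its one-form \eqref{jdef}, and let $j_H$ be the harmonic part of $j$. By \eqref{A3}, $d^*j=0$.

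These objects are singular at $y$, but this causes no difficulty. The identities and comparisons below may be carried out with $\delta_y$ replaced by a smooth non-negative function of integral one. As that function tends to $\delta_y$, the corresponding $G$ converges in $L^p$ for $p<2$, while $\eta$ and $j$ converge in $L^q$ for $q<4$. All of them converge locally uniformly away from $y$, and $j_H$ converges in H\"older norm.

\begin{lemma}\label{Asym}
As $x\to y$, we have $|\eta(x)|^2/G(x)\to\rho(y)/4\pi^2$.
\end{lemma}

\begin{proof}
Take coordinates centred at $y$ in which $g$ is Euclidean at the origin, let $r=|x|$, and trivialize the spinor bundles. Then $G=(4\pi^2r^2)^{-1}+O(r^{-1})$. Let
\begin{align*}
\eta_0=-\frac{x\cdot\psi(y)}{4\pi^2r^2},
\end{align*}
cut off away from $y$. The Euclidean Dirac operator sends $r^{-2}x\cdot\psi(y)$ to $-2r^{-2}\psi(y)$, so $D(\eta-\eta_0)=O(r^{-1})$. A parametrix of $D$ has kernel of order $\mathrm{dist}^{-3}$. Hence $\eta-\eta_0=O(|\log r|)$, and the lemma follows.
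\end{proof}

\begin{theorem}\label{Point}
For every $y\in M^4$,
\begin{align}
|\eta|^2&\le\frac{G}{4m}\ \text{ on }M^4\setminus\{y\},\qquad\rho(y)\le\frac{\pi^2}{m},\label{crude}\\
\rho(y)&\le\frac{\pi^2}{2m}+32\pi^2\|j_H\|_{L^2}^2.\label{sharp}
\end{align}
\end{theorem}

\begin{proof}
Let $u=G-\frac1{8m}$, so that $\cL u=\delta_y-\frac{\rho}{2m}$. For the section $(u,\eta)$ of $V$, the spinor $\xi$ of Proposition \ref{WF1} is $-\psi/4m$. Therefore $\cP_0(u,\eta)=(\delta_y,0)$, and Lemma \ref{Kato} gives $u^2+|\eta|^2\le G^2$. This implies the first inequality of \eqref{crude}. The second then follows from Lemma \ref{Asym}.

For \eqref{sharp}, Hodge theory gives an exact two-form $\gamma$ with $j-j_H=d^*\gamma$. Then $\alpha=\gamma+\star\gamma$ is self-dual, and $d^*\alpha=j-j_H$. Consider
\begin{align}\label{Phidef}
\Phi=\Big(G-\frac1{8m},\ \eta,\ \frac1{16m},\ \alpha\Big).
\end{align}
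In the notation of Theorem \ref{WF2},
\begin{align*}
w=G-\frac3{16m},\qquad\xi=-\frac{\psi}{8m},\qquad\beta=-j_H.
\end{align*}
Since $\cL a=\rho/4m$ and $dj_H=0$, formula \eqref{WF} becomes
\begin{align}\label{PPhi}
\cP\Phi=\delta_y\Pi+F,\qquad F=(0,\,4\ii\,j_H\cdot\psi,\,0,\,0).
\end{align}
The section $\Phi_1=\cP^{-1}F=(u_1,\eta_1,a_1,\alpha_1)$ is continuous. As $\cP$ is self-adjoint and positive,
\begin{align}\label{u1}
\begin{split}
u_1(y)&=\int\langle\Phi_1,\cP(\Phi-\Phi_1)\rangle\,dv=\int\langle F,\Phi\rangle\,dv-\int\langle\cP\Phi_1,\Phi_1\rangle\,dv\\
&\le8\int\langle j_H,j\rangle\,dv=8\|j_H\|_{L^2}^2.
\end{split}
\end{align}
On the other hand, Lemma \ref{Kato} gives $|\Phi-\Phi_1|\le G$. In particular,
\begin{align*}
\Big(G-\frac1{8m}-u_1\Big)^2+2|\eta-\eta_1|^2\le G^2.
\end{align*}
Subtract $G^2$, divide by $G$, and let $x\to y$. By Lemma \ref{Asym},
\begin{align*}
\frac{\rho(y)}{2\pi^2}\le\frac1{4m}+2u_1(y).
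\end{align*}
Together with \eqref{u1}, this is \eqref{sharp}.
\end{proof}

When $b_1=0$ we have $j_H=0$, and \eqref{sharp} is the estimate \eqref{Schwarz}, because $S=24\rho$. In general the error term can be made small on a covering space. Note that the standing assumptions pass to finite covers: $b_2>0$ because $\tau<0$, and $Y^+>0$ by Lemma \ref{AubinLem} below.

\begin{theorem}\label{Cover}
For every $\epsilon>0$ there is a finite cover of $M^4$ on which the metric of Proposition \ref{GaugeProp} satisfies
\begin{align*}
\max S\cdot\int S\,dv\le288\pi^2+\epsilon.
\end{align*}
\end{theorem}

We postpone the proof to the Appendix. To return from the cover we use Aubin's argument \cite{Aubin}.

\begin{lemma}\label{AubinLem}
If $M'\to M^4$ is a connected finite cover, then $Y^+(M^4)\le Y^+(M')$. The inequality is strict if the cover is non-trivial and $Y^+(M')<8\sqrt6\,\pi$.
\end{lemma}

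\begin{proof}
Given $\phi$ on $M'$, let $\bar\phi^2$ be the sum of $\phi^2$ over the fibres. Then
\begin{align*}
\int\bar\phi\,\cL\bar\phi\,dv\le\int\phi\,\cL\phi\,dv,\qquad\int\bar\phi^4\,dv\ge\int\phi^4\,dv.
\end{align*}
This proves the first statement. If $Y^+(M')<8\sqrt6\,\pi$, the infimum in \eqref{conf} is attained by a positive function (see \cite{Aubin,Gursky,Itoh}). For such a function the second inequality is strict when the cover is non-trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{General}]
For any metric with $S\ge0$,
\begin{align}\label{chain}
(Y^+)^2\le\frac{\left(\int S\,dv\right)^2}{\Vol}\le\max S\cdot\int S\,dv.
\end{align}
So Theorem \ref{Cover} and Lemma \ref{AubinLem} give $Y^+\le12\sqrt2\,\pi$. Equality holds for $(\CPb,g_{FS})$.

Conversely, suppose that $Y^+=12\sqrt2\,\pi$. If $b_1>0$, then $M^4$ has a connected double cover $M'$. The bound just proved applies to $M'$, and Lemma \ref{AubinLem} gives $Y^+(M^4)<Y^+(M')\le12\sqrt2\,\pi$, a contradiction. Hence $b_1=0$. By \eqref{Schwarz}, equality holds throughout \eqref{chain}, so $\rho\equiv\pi^2/2m$.

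Fix $y$ and let $\Phi$ be as in \eqref{Phidef}. Now $\cP\Phi=\delta_y\Pi$. On $M^4\setminus\{y\}$ put
\begin{align*}
\Psi=\Phi/G,\qquad H=G\,(1-|\Psi|^2).
\end{align*}
Then $H\ge0$ by Lemma \ref{Kato}. The equations $\cL G=0$ and $\cP\Phi=0$ give
\begin{align}\label{LH}
\cL H=2G\left(|\tn\Psi|^2+\langle\cQ\Psi,\Psi\rangle\right)\ge0.
\end{align}
Moreover, by \eqref{norm} and Lemma \ref{Asym},
\begin{align}\label{Hlim}
\limsup_{x\to y}H\le\frac1{4m}-\frac{\rho(y)}{2\pi^2}=0.
\end{align}
If $H$ were not identically zero, it would be positive by the strong maximum principle. On a small ball $B$ about $y$, we could then choose $h>0$ with $\cL h=0$ and $h\le H$ on $\partial B$. The maximum principle gives $h\le H+tG$ in $B\setminus\{y\}$ for every $t>0$. Thus $h\le H$, contradicting \eqref{Hlim}.

So $H\equiv0$, and by \eqref{LH} the section $\Psi$ is parallel. It has unit length, and its first component tends to $1$ at $y$. Hence it extends to a parallel section on $M^4$ with $\Psi(y)=\Pi(y)$.

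Let $\mathcal A\subset\End V$ be the subbundle spanned by the parallel sections. It is a bundle of $*$-algebras preserved by $\tn$. As $y$ was arbitrary, $\Pi$ is a section of $\mathcal A$. By \eqref{comm}, so is
\begin{align*}
\tn_X\Pi=(0,\,X\cdot\psi,\,0,\,0)
\end{align*}
for every vector field $X$. Since $\psi$ has no zeros, these elements together with $\Pi$ generate $\End V$ at each point. Thus $\End V$ is trivialized by its parallel sections, which form a $*$-algebra isomorphic to the $3\times3$ complex matrices. In this trivialization $\Pi$ maps $M^4$ to the space of rank one projections, which is $\mathbb{CP}^2$ with a multiple of $g_{FS}$, and
\begin{align*}
|d\Pi(X)|^2=2\rho|X|^2.
\end{align*}
As $\rho$ is constant, $\Pi$ is a local homothety. It is therefore a covering, and so a diffeomorphism. It reverses the complex orientation because $b_+(M^4)=0$.
\end{proof}

\subsection{The corollaries}

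\begin{proof}[Proof of Corollary \ref{SupCor}]
The upper bound and the last statement are contained in Theorem \ref{General}. For the lower bound we follow Kobayashi \cite{Kob}.

Modify $g_{FS}$ in a small ball so that it is flat near the centre. This can be done with bounded curvature and a $C^1$-small change of metric. Then $S$ changes by a function of small $L^2$-norm, so $Y^+$ changes by a small amount. On $S^1\times S^3$ take a product metric with $Y^+=Y>12\sqrt2\,\pi$. Now form the conformal connected sum, using round cylindrical necks of length $L$. On the necks $W^+=0$ and $S$ is a positive constant.

Let $\phi$ have $\|\phi\|_{L^4}=1$ and bounded energy $\int\phi\,\cL\phi\,dv$. Each neck has a segment of unit length on which the $W^{1,2}$-norm of $\phi$ is $O(L^{-1/2})$. Cutting off there splits $\phi$ into functions $\phi_i$ on the summands. The total energy and the integral of the fourth power change by $O(1/L)$. Since $\sum\|\phi_i\|_{L^4}^2\ge(\sum\|\phi_i\|_{L^4}^4)^{1/2}$, the constant $Y^+$ of the sum is at least the smallest $Y^+$ of a summand, up to an error $O(1/L)$.
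\end{proof}

\begin{proof}[Proof of Corollary \ref{PinchCor}]
Since $W^+$ is trace-free, $6\lambda\le2\sqrt6\,|W^+|$. The Cauchy--Schwarz inequality and the conformal invariance of $\|W^+\|_{L^2}$ then give $Y\le Y^++2\sqrt6\,\|W^+\|_{L^2}$. Hence $Y^+\ge12\sqrt2\,\pi$, and Theorem \ref{General} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{SingerCor}]
By Theorem \ref{Main}, either the manifold is LCF, or $Y=12\sqrt2\,\pi$ and it is conformal to $(\CPb,g_{FS})$. The latter is unobstructed, for instance by Theorem \ref{GGThm}. A closed LCF four-manifold of positive scalar curvature has a finite cover diffeomorphic to $S^4$ or to a connected sum of copies of $S^1\times S^3$ \cite{Izeki,CTZ}. Every LCF metric on such a cover is unobstructed, by a theorem of Eastwood and Singer (see \cite[Theorem 8.2]{Leb04}). The kernel of the adjoint of the linearized operator pulls back injectively to the cover, so it vanishes on $M^4$ too.
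\end{proof}

\section{Appendix: The proof of Theorem \ref{Cover}}

We show that the term $\|j_H\|_{L^2}$ in \eqref{sharp} tends to zero along a tower of covers, uniformly in $y$. The reason is that the measure $\rho\,dv$ stays concentrated in a ball of fixed size, and on such a ball closed one-forms eventually become exact.

Fix a smooth $g_0$ in the conformal class with $S_{g_0}>0$. Since $\pi_1(M^4)$ is finitely generated, it has a decreasing sequence of finite index normal subgroups $\Gamma_\nu$ such that every finite index subgroup contains one of them. Let $M_\nu$ be the corresponding covers. On $M_\nu$ let $g=f^2g_0$ be the metric of Proposition \ref{GaugeProp}. Scale $\psi$, and with it $f$, so that $m=1$. Then $d\mu=\rho\,dv$ is a probability measure, and $\rho\le\pi^2$ by \eqref{crude}.

Distances and balls refer to $g_0$, while unlabelled norms refer to $g$. The letters $C$ and $c$ denote positive constants that depend only on $(M^4,g_0)$. By \eqref{conf} we have $\int f\,\cL_{g_0}f\,dv_{g_0}=4$, so
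\begin{align}\label{fbound}
\|f\|_{W^{1,2}(g_0)}\le C.
\end{align}

\begin{lemma}\label{Poinc}
For every Lipschitz function $\phi$ on $M_\nu$, with $\mu$-average $\bar\phi$,
\begin{align*}
\int(\phi-\bar\phi)^2\,d\mu\le\tfrac16\|d\phi\|_{L^2}^2=\tfrac16\int f^2|d\phi|_{g_0}^2\,dv_{g_0}.
\end{align*}
\end{lemma}

\begin{proof}
We may assume $\bar\phi=0$. By \eqref{solv} we can solve $D\sigma=\phi\psi$ with $\sigma\in\Gamma(\Sp_+)$. Then \eqref{Lich} gives $6\int\rho|\sigma|^2dv\le\|D\sigma\|_{L^2}^2=\int\phi^2d\mu$. Therefore
\begin{align*}
\int\phi^2d\mu=\int(\sigma,d\phi\cdot\psi)\,dv\le\|d\phi\|_{L^2}\Big(\tfrac16\int\phi^2d\mu\Big)^{1/2},
\end{align*}
which is the claim.
\end{proof}

\begin{lemma}\label{Conc}
There is a point $x_\nu\in M_\nu$ such that $\mu\big(M_\nu\setminus B_T(x_\nu)\big)\le C/T^2$ for all $T>0$.
\end{lemma}

\begin{proof}
Cover $M_\nu$ by balls $B^i$ of a fixed small radius, with bounded overlap. By the Sobolev inequality on each ball,
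\begin{align*}
\mu(B^i)\le\pi^2\int_{B^i}f^4\,dv_{g_0}\le C\|f\|_{W^{1,2}(B^i,g_0)}^4.
\end{align*}
Using \eqref{fbound}, we get $1\le\sum\mu(B^i)\le C\max_i\mu(B^i)^{1/2}$. So some ball has measure at least $c$; let $x_\nu$ be its centre. Apply Lemma \ref{Poinc} to $\phi=\mathrm{dist}(x_\nu,\cdot)$. Its variance is at most $C$ by \eqref{fbound}, and it is bounded on a set of measure at least $c$. Hence $\int\phi^2d\mu\le C$, and Chebyshev's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{Exact}
Given $T$, for all large $\nu$ every closed one-form on $M_\nu$ is exact on every ball of radius $3T$.
\end{lemma}

\begin{proof}
A loop in such a ball, based at its centre, is homotopic to a product of loops of length at most $6T+1$. Loops of this length represent only finitely many conjugacy classes of $\pi_1(M^4)$. So when $\nu$ is large, those which lie in $\Gamma_\nu$ lie in every $\Gamma_{\nu'}$. Such an element belongs to every finite index subgroup of $\Gamma_\nu$, and is therefore killed by every homomorphism $\Gamma_\nu\to\mathbb Z$. Thus closed one-forms have zero period on it.
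\end{proof}

\begin{proof}[The proof of Theorem \ref{Cover}]
Write $B_T=B_T(x_\nu)$. Take $T$ large enough that $\mu(B_T)\ge\frac12$ for all $\nu$, and then take $\nu$ as in Lemma \ref{Exact}.

\begin{claim}\label{Claim}
Let $\gamma$ be a closed one-form of class $C^1$ on $M_\nu$ with $\|\gamma\|_{L^2}=1$. Then there are a Lipschitz function $\phi$ and a set $E$ such that
\begin{align*}
\|\gamma-d\phi\|_{L^2}\le C,\qquad\gamma=d\phi\ \text{ outside }E,\qquad\mu(E)\le C/T^2.
\end{align*}
\end{claim}

Assume the claim for the moment, and fix $y\in M_\nu$. If $j_H\ne0$, apply the claim to $\gamma=j_H/\|j_H\|_{L^2}$. Since $d^*j=0$,
\begin{align*}
\|j_H\|_{L^2}=\int\langle j,\gamma-d\phi\rangle\,dv\le C\Big(\int_E|j|^2dv\Big)^{1/2}.
\end{align*}
By \eqref{A1} and \eqref{crude} we have $|j|^2=\rho|\eta|^2\le\frac14\rho G$. Hence
\begin{align}\label{jH}
\|j_H\|_{L^2}^2\le C\int_EG\,d\mu\le C\Big(T\mu(E)+\pi^2\int_{\{G>T\}}G\,dv\Big).
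\end{align}
To bound the last integral, test the equation $\cL G=\delta_y$ with $G_t=\min(G,t)$. This gives $\int(|dG_t|^2+4\rho G_t^2)\,dv\le t$. By \eqref{conf} and Lemma \ref{AubinLem},
\begin{align*}
t^2\Vol\{G\ge t\}^{1/2}\le\|G_t\|_{L^4}^2\le\frac{6t}{Y^+(M^4)}.
\end{align*}
So $\Vol\{G\ge t\}\le C/t^2$, and therefore $\int_{\{G>T\}}G\,dv\le C/T$. Now \eqref{jH} gives $\|j_H\|_{L^2}^2\le C/T$ for every $y$. By \eqref{sharp},
\begin{align*}
\max S\cdot\int S\,dv=576\max\rho\le288\pi^2+C/T.
\end{align*}
Since $T$ may be taken as large as we like, it only remains to prove the claim.

\begin{proof}[Proof of Claim \ref{Claim}]
Write $\gamma=dh$ on $B_{3T}$. Add a constant to $h$ so that $0$ is a median of $h$ with respect to $\mu|_{B_T}$, and let $h_T=\max(-T,\min(h,T))$. Let $\zeta$ be a cutoff with values in $[0,1]$ that equals $1$ on $B_T$, vanishes outside $B_{2T}$, and has $|d\zeta|_{g_0}\le1/T$. Put $\phi=\zeta h_T$. By \eqref{fbound},
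\begin{align*}
\|d\phi\|_{L^2}\le1+T\|d\zeta\|_{L^2}\le1+\|f\|_{L^2(g_0)}\le C.
\end{align*}
By Lemma \ref{Poinc} the variance of $\phi$ is at most $C$. Each of the sets $\{\phi\ge0\}$ and $\{\phi\le0\}$ has measure at least $\frac14$, so $\int\phi^2d\mu\le C$. We have $\gamma=d\phi$ outside
\begin{align*}
E=(M_\nu\setminus B_T)\cup\{|\phi|\ge T\},
\end{align*}
and $\mu(E)\le C/T^2$ by Lemma \ref{Conc} and Chebyshev's inequality.
\end{proof}
\end{proof}

\end{document}
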